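\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\begin{document}
\title{On polynomial interpolation on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theorem of Alexander and Hirschowitz settles first order interpolation at general points of $\PP^n$. We prove that it holds on every complex projective variety, with no new exceptions. Let $A$ be an ample globally generated line bundle on a variety of dimension $n$, and let $L$ be a line bundle which is $0$-regular with respect to $A$. For $d\ge3$, a general union of subschemes of double points has maximal rank on $L\otimes A^d$, apart from five known cases on $\PP^2,\PP^3,\PP^4$. The bound $d\ge3$ is optimal. For points of multiplicity at most $m$, we prove maximal rank for $d\ge20nm^9$. This makes the asymptotic theorem of Alexander and Hirschowitz effective, with a bound independent of the variety.
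\end{abstract}

\section{Introduction}

Let $X$ be an integral complex projective variety of dimension $n\ge1$, possibly singular, and let $A$ be an ample globally generated line bundle on $X$. For a line bundle $L$ put $L(d)=L\otimes A^d$. Throughout the paper $L$ is assumed $0$-regular in the sense of Castelnuovo and Mumford:
\[H^i(X,L(-i))=0\quad\text{for all }i>0.\]
Every line bundle satisfies this after a twist. The basic example is $(X,A,L)=(\PP^n,\OO(1),\OO)$, where the sections of $L(d)$ are the polynomials of degree $\le d$ in $n$ variables.

At a smooth point $p$, assigning the value of a section and $\ell-1$ of its directional derivatives amounts to assigning its restriction to a subscheme of length $\ell$ of the double point $2p$. Assigning all derivatives of order $<m$ corresponds to the fat point $mp$, with ideal $\mm_p^m$. A finite scheme $Z$ has \emph{maximal rank} on $L(d)$ if it imposes $\min\{\deg Z,\,h^0(L(d))\}$ conditions on the sections. Our main result solves the first order problem.

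\begin{thm}\label{main1}
Let $d\ge3$, and let $Z\subset X$ be a general union of $k$ subschemes of double points, of lengths $\ell_1\ge\dots\ge\ell_k\ge1$. Then $Z$ has maximal rank on $L(d)$, except when $X=\PP^n$, $L(d)=\OO(e)$ and one of the following holds:
\[
\begin{array}{llll}
a)&n=2,\ e=4,&k=5,&\ell_1=\dots=\ell_5=3;\\
b)&n=3,\ e=4,&k=9,&\ell_1=\dots=\ell_9=4;\\
b')&n=3,\ e=4,&k=9,&\ell_1=\dots=\ell_8=4,\ \ell_9=3;\\
c)&n=4,\ e=3,&k=7,&\ell_1=\dots=\ell_7=5;\\
d)&n=4,\ e=4,&k=14,&\ell_1=\dots=\ell_{14}=5.
\end{array}
\]
\end{thm}

The second result concerns derivatives of any order.

\begin{thm}\label{main2}
If $d\ge20nm^9$, then every general union of fat points of multiplicities at most $m$ has maximal rank on $L(d)$.
\end{thm}

For $X=\PP^n$ and double points, Theorem \ref{main1} is the Alexander--Hirschowitz theorem \cite{AH1}. It states that $k$ general double points have maximal rank on $\OO(e)$, $e\ge3$, unless $(n,e,k)$ is $(2,4,5)$, $(3,4,9)$, $(4,3,7)$ or $(4,4,14)$, in which cases they impose $\binom{n+e}n-1$ conditions. We use this theorem in our proof. Its extension to subschemes of double points of $\PP^n$ is due to Brambilla and Ottaviani \cite{BO}. Analogues are known for special varieties, such as products of projective spaces embedded in degrees at least three \cite{GO,ABGO} and smooth quadrics \cite{CF}.

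On an arbitrary variety, Alexander and Hirschowitz \cite{AH2} proved maximal rank for $d$ sufficiently large, with a threshold depending on $X,A,L$ and $m$. See also \cite{Li} for double points on surfaces. The two theorems above show that the dependence on $X,A,L$ enters only through the regularity, and they give the optimal threshold for $m=2$. We do not expect the exponent $9$ to be optimal.

\begin{coro}\label{cor}
Exclude $\OO(4)$ on $\PP^2,\PP^3,\PP^4$ and $\OO(3)$ on $\PP^4$. Let $M$ be one of the following line bundles:
\begin{enumerate}
\item $L(d)$ with $d\ge3$;
\item $K_X\otimes A^d\otimes B$ with $d\ge n+4$, where $X$ is smooth and $B$ is nef;
\item $\OO_X(d)$ with $d\ge r+2$, where $X$ is embedded in a projective space with $r$-regular ideal sheaf, $r\ge1$.
\end{enumerate}
Put $N=h^0(M)$. Then $M$ is very ample, and for every $k$ the $k$-th secant variety of $X\subset\PP^{N-1}$ has dimension $\min\{k(n+1),N\}-1$. In particular the generic rank is $\lceil N/(n+1)\rceil$.
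\end{coro}

Indeed $K_X\otimes A^{n+1}\otimes B$ is $0$-regular by Kodaira vanishing, and so is $\OO_X(r-1)$ in the third case. The claim follows from Theorem \ref{main1} and Terracini's lemma; for very ampleness see Section 2.

The bound $d\ge3$ cannot be lowered, even if $\PP^n$ is set aside. On $\PP^1\times\PP^1$ take $A=\OO(1,1)$ and $L=\OO(2b,0)$ with $b\ge1$. Then $h^0(L(2))=3(2b+3)$, but the square of the curve of bidegree $(b+1,1)$ through $2b+3$ general points is singular at all of them.

The passage from double points to their subschemes is given by a formula valid for every linear system.

\begin{thm}\label{main3}
Let $V$ be any space of sections of a line bundle on $X$, and let $r_j$ be the number of conditions imposed on $V$ by $j$ general double points. A general union of subschemes of double points of lengths $\ell_1\ge\dots\ge\ell_k\ge1$ imposes on $V$ exactly
\[\min_{0\le j\le k}\Big(r_j+\sum_{i>j}\ell_i\Big)\]
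conditions.
\end{thm}

The proofs of Theorems \ref{main1} and \ref{main2} are by induction on $n$. They use the differential Horace method \cite{AH1,AH2} and a stationarity argument due to \AA dlandsvik \cite{Ad}, Nenashev \cite{Ne}, and Taveira Blomenhofer and Casarotti \cite{BC}. These two tools were combined in \cite{ABGO} for Segre--Veronese varieties. There the stationarity argument is concluded by the irreducibility of a group representation. Here there is no group, and its place is taken by two consequences of regularity: the convexity used in Lemma \ref{window}, and the inequality of Lemma \ref{jets}.

Theorem \ref{main3} is proved in Section 3. Sections 4--6 prove Theorem \ref{main1}, the delicate case being $d=3$. Section 7 proves Theorem \ref{main2}. No computer calculation is needed.

\section{Preliminaries}

Choose $n+1$ sections of $A$ with no common zero. They define a finite map $\pi:X\to\PP^n$ of degree $\delta=A^n$. Let $X_0\subset\dots\subset X_n=X$ be the preimages of a general flag of linear spaces. By Bertini's theorem $X_i$ is integral for $i\ge1$, and $X_0$ consists of $\delta$ smooth points. We write $D=X_{n-1}$ and denote its equation by $y$.

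By Mumford's lemma \cite[\S1.8]{La}, $\pi_*L$ is globally generated and $L(d)$ is $0$-regular for $d\ge0$. Thus $H^0(L)$ maps onto the sections of $L$ on each fibre of $\pi$, and $L(d)$ is very ample for $d\ge1$. Each $L|_{X_i}$ is again $0$-regular, and the restriction of sections of $L(d)$ from $X_i$ to $X_{i-1}$ is onto for $d\ge0$. Put
\[h_i(d)=h^0(X_i,L(d)),\qquad b_0=\delta,\qquad b_i=h_i(-1)\quad(1\le i\le n).\]
For $d\ge0$ we get $h_j(d)=h_{j-1}(d)+h_j(d-1)$, hence
\begin{equation}\label{hilb}
h_j(d)=\sum_{i=0}^j b_i\binom{j-i+d}{d},\qquad h_{j-1}(d)\le\frac j{j+d}\,h_j(d).
\end{equation}
In particular the $b_i$ do not depend on the flag. A nonzero section stays nonzero on a general hyperplane section, so $b_i=0$ implies $b_{i+1}=0$.

For a space of sections $V$ and a scheme $Z$, we write $V(-Z)$ for the sections vanishing on $Z$. We say that $Z$ \emph{kills} $V$ if $V(-Z)=0$. The residual scheme $Z:D$ is defined by the ideal $I_Z:(y)$. For a general point $q\in D$, we denote by $\mu^*q$ the scheme with ideal $\mm_q^\mu+(y^{\mu-1})$. Thus $2^*q$ is a double point of $D$.

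We include a proof of the form of the differential Horace lemma \cite{AH2} that we need.

\begin{lemma}\label{horace}
Let $V$ be a space of sections of a line bundle, and put $V'=\{G:yG\in V\}$. Let $W\subset X$ be a finite scheme and let $q_1,\dots,q_\varepsilon$ be general points of $D$. Assume that $(W\cap D)\cup\{q_1,\dots,q_\varepsilon\}$ kills $V|_D$. Then, for general $x_i\in X$ and any $\mu_i\ge1$,
\[\dim V\Big(-W-\sum\mu_ix_i\Big)\le\dim V'\Big(-(W:D)-\sum\mu_i^*q_i\Big).\]
\end{lemma}

\begin{proof}
Put $e=\prod\mu_i$. In local coordinates $(u,y)$ centred at $q_i$, let $x_i(\tau)=(0,\tau^{e/\mu_i})$. By semicontinuity it suffices to bound the limit, as $\tau\to0$, of the spaces $V(-W-\sum\mu_ix_i(\tau))$. Every element $F_0$ of this limit extends to a holomorphic family $F_\tau$ in these spaces.

Taylor's formula gives $F_\tau(q_i)=O(\tau^e)$ for all $i$. By the hypothesis, $F_\tau|_D=O(\tau^e)$. So $F_0=yG$ with $G\in V'(-(W:D))$.

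Fix $i$, and write $\mu=\mu_i$ and $\theta=\tau^{e/\mu}$. For $|\beta|<\mu$ we have
\[\partial_u^\beta F_\tau(0,y)=(y-\theta)^{\mu-|\beta|}g_\tau(y).\]
Setting $y=0$ gives $g_\tau(0)=O(\theta^{|\beta|})$. Hence $\partial^\beta_uF_0(0,y)$ is divisible by $y^\mu$ if $\beta=0$, and by $y^{\mu-|\beta|+1}$ otherwise. This says that $G$ vanishes on $\mu^*q_i$.
\end{proof}

Next consider finitely many irreducible families of finite subschemes of $X$, indexed by $a$. For $\mathbf k=(k_a)$, let $t(\mathbf k)$ be the dimension of the subspace of $V$ vanishing on $k_a$ general members of each family. The increments $\iota_a(\mathbf k)=t(\mathbf k)-t(\mathbf k+\mathbf e_a)$ are nonincreasing in $\mathbf k$. The following lemma is a version of the argument of \cite{Ad,Ne,BC}.

\begin{lemma}\label{stat}
Assume that $\iota_a(\mathbf k+\mathbf e_b)=\iota_a(\mathbf k)$ for all $a,b$. Then there is a subspace $U\subseteq V$ on which a general member of the family $a$ imposes exactly $\rho_a=\iota_a(\mathbf k)$ conditions, and
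\[t(\mathbf k)=\dim U-\sum k_a\rho_a.\]
\end{lemma}

\begin{proof}
For a member $\xi$ of one of the families, let $T_\xi=V(-\xi)^\perp\subseteq V^*$. Let $\Lambda$ be the sum of these spaces over a general configuration of type $\mathbf k$. By hypothesis, for a further general $\xi$, the space $K_\xi=T_\xi\cap\Lambda$ does not change when a general member is added to the configuration. Hence it does not change when one member is exchanged for another, and so it is independent of the general configuration.

Let $K$ be the span of the $K_\xi$, for general $\xi$ in all the families. Finitely many of them span $K$. Thus $K\subseteq\Lambda$ for a general configuration, and $T_\xi\cap K=K_\xi$. Put $U=K^\perp$. A general member of the family $a$ imposes $\rho_a$ conditions on $U$. Since $\Lambda^\perp\subseteq U$, it also imposes $\rho_a$ conditions on $U$ after the whole configuration has been imposed. By monotonicity all earlier increments on $U$ equal $\rho_a$, and the formula follows.
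\end{proof}

\section{Subschemes of double points}

We prove Theorem \ref{main3} by differentiating linear relations, as in the treatment of curvilinear schemes in \cite{CM}.

\begin{proof}[Proof of Theorem \ref{main3}]
The first $j$ schemes impose at most $r_j$ conditions, so the minimum is an upper bound.

Let $J_x$ be the $(n+1)$-dimensional space of functionals $F\mapsto cF(x)+\partial_wF(x)$ on $1$-jets at $x$. A subscheme of $2x$ of length $\ell$ corresponds to an $\ell$-dimensional subspace of $J_x$ containing the evaluation at $x$. For a general configuration $(x_i,R_i)$, let $S$ be the image of $\bigoplus R_i\to V^*$.

We claim that if $(v_1,\dots,v_k)$ is in the kernel and $v_i\ne0$, then $J_{x_i}$ maps into $S$. The rank is locally constant, so the relation extends along any deformation of $(x_i,R_i)$ that fixes the other data. Differentiating shows that the derivative of $v_i$ lies in $S$. Write $v_i=(c,w)$.
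\begin{itemize}
\item If $w\ne0$, fix $x_i$ and move $R_i$. Modulo $R_i$, the derivative is an arbitrary element of $J_{x_i}$.
\item If $w=0$, move $x_i$ in an arbitrary direction $w'$. Modulo $R_i$, the derivative is $c\,\partial_{w'}$, with $c\ne0$.
\end{itemize}
This proves the claim.

Let $I$ be the set of indices $i$ such that $J_{x_i}$ maps into $S$. Replace $R_i$ by $J_{x_i}$ for $i\in I$. This does not change $S$, and the new configuration is general of its type. By the claim, its relations involve no index outside $I$. Hence
\[\dim S=r_{|I|}+\sum_{i\notin I}\ell_i\ \ge\ r_{|I|}+\sum_{i>|I|}\ell_i.\qedhere\]
\end{proof}

Put $N=\dim V$. If $r_j=\min\{j(n+1),N\}$ for all $j$, the formula gives maximal rank for all lengths. In each of the four exceptional systems of Alexander and Hirschowitz, exactly one value of $j$ fails, and there $r_j=N-1$. Maximal rank then fails precisely when $k=j$ and $\sum\ell_i\ge N$. These are the five cases of Theorem \ref{main1}.

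If $\delta=1$, then $\pi$ is an isomorphism and $L=\OO(a)$ with $a\ge0$, so Theorem \ref{main1} is proved. It remains to treat double points when $\delta\ge2$.

\section{Estimates for double points}

Let $t_d(l)$ be the dimension of the space of sections of $L(d)$ singular at $l$ general points, and put $c=\binom n2$.

\begin{lemma}\label{window}
Let $d\ge1$ and $E=h_n(d)-l(n+1)$. Then
\[t_d(l)\le\max\{E,c\}\qquad\text{and}\qquad t_d(l)\le\max\{E+c,0\}.\]
\end{lemma}

\begin{proof}
Write $t=t_d$ and $\iota_j=t(j-1)-t(j)$, and set $\iota_0=n+1$ and $h_{-1}(d)=0$. Note that $\iota_1=n+1$. We first show that
\begin{equation}\label{flat}
\iota_j=\iota_{j+1}=z+1\quad\Longrightarrow\quad t(j)\le h_z(d)-j(z+1).
\end{equation}
For $j=0$ this is clear. Otherwise Lemma \ref{stat} gives a subspace $U$ with $t(j)=\dim U-j(z+1)$, on which a general double point imposes $z+1$ conditions. If $z=-1$, then $U=0$. If $z\ge0$, the rational map defined by $U$ has image of dimension $z$, and a general $X_z$ dominates this image. Hence $U$ injects into $H^0(X_z,L(d))$, which proves \eqref{flat}.

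The function $g(z)=h_z(d)-l(z+1)$ is convex on the integers $-1\le z\le n$, because its successive differences $h_z(d-1)-l$ are nondecreasing. Moreover $g(-1)=0$ and $g(n)=E$. Below, $\binom a2$ is taken to be $0$ for $a<2$.

For the first inequality, if $\iota_l=n+1$ then $t(l)=E$. Otherwise take the least $j\ge l$ with $\iota_j=\iota_{j+1}$, and call this value $z+1$. Then $n\ge\iota_l>\dots>\iota_j=z+1$, and \eqref{flat} gives
\[t(l)\le g(z)+\sum_{i=l+1}^j(\iota_i-z-1)\le g(z)+\binom{n-z-1}2.\]
The right side is convex in $z$, and its values at $z=-1$ and $z=n$ are $c$ and $E$.

For the second inequality we may assume $t(l)>0$, so that $\iota_{l+1}\ge1$. Take the largest $j\le l$ with $\iota_j=\iota_{j+1}$, and call this value $z+1$. Then $z+1=\iota_{j+1}>\dots>\iota_{l+1}\ge1$, and \eqref{flat} gives
\[t(l)\le g(z)+\sum_{i=j+1}^l(z+1-\iota_i)\le g(z)+\binom z2.\]
The right side is again convex, with end values $0$ and $E+c$.
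\end{proof}

For $n=1$ we have $c=0$, so the lemma proves Theorem \ref{main1} for curves. For $d=1$ we need a second estimate.

\begin{lemma}\label{linear}
We have $t_1(h_n(0))=0$.
\end{lemma}

\begin{proof}
We use induction on $n$, starting from the $\delta$ points of $X_0$. Place $h_{n-1}(0)$ of the points generally on $D$, taking all of $D$ if $n=1$. Place the remaining $b_n$ points generally on $X$. By induction, a section singular at all of them has the form $yG$. The section $G\in H^0(L)$ vanishes at the $h_{n-1}(0)$ points on $D$, so $G=yG'$. Finally $G'\in H^0(L(-1))$ vanishes at $b_n$ general points, so $G'=0$.
\end{proof}

\section{Cubic and higher twists}

In this section $n\ge2$, $\delta\ge2$ and $d\ge3$. Let $k$ be the floor or the ceiling of $h_n(d)/(n+1)$, and put
\[s=h_n(d)-k(n+1),\qquad P=h_{n-1}(d),\qquad Q=h_{n-1}(d-1).\]
Write $P=nv+\varepsilon$ with $0\le\varepsilon\le n-1$, and set
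\[w=k-v-\varepsilon,\qquad\Theta=Q-v-n\varepsilon.\]
Then $|s|\le n$ and
\begin{equation}\label{w}
(n+1)w=h_n(d-1)-v-n\varepsilon-s=h_n(d-2)+\Theta-s.
\end{equation}

\begin{lemma}\label{conda}
We have $v\ge c+\varepsilon$.
\end{lemma}

\begin{proof}
Since $n(v-\varepsilon)\ge P-(n^2-1)$, it suffices to have $P\ge n(n+1)^2/2$. By \eqref{hilb}, this holds if $d\ge4$, because then $P\ge2\binom{n+3}4$. It also holds if $d=3$ and $b_0+b_1\ge3$, because then $P\ge2\binom{n+2}3+\binom{n+1}3$.

There remains the case $d=3$, $b_0=2$, $b_1=0$. Here $|L|$ is a base point free pencil, and it separates the two points of a general fibre of $\pi$. The image of $X$ in $\PP^n\times\PP^1$ is therefore an irreducible hypersurface
\[f_0z_0^2+f_1z_0z_1+f_2z_1^2=0,\]
where $f_0,f_1,f_2$ are forms of the same positive degree on $\PP^n$. It is finite over $\PP^n$, so the $f_i$ have no common zero. This forces $n=2$, and then $v=4$, $\varepsilon=0$, $c=1$.
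\end{proof}

\begin{lemma}\label{condb}
We have $w\ge0$ and $t_{d-2}(w)\le\max\{s,0\}$, except possibly when $n=4$, $d=3$ and $(b_0,\dots,b_4)=(2,1,1,1,1)$.
\end{lemma}

\begin{proof}
Put $\beta=\sum ib_i$. By \eqref{w}, $\Theta\ge0$ implies $w\ge0$. Each of the following conditions is sufficient for the lemma.
\begin{enumerate}
\item[(A)] $\Theta\ge c$. Then \eqref{w} and Lemma \ref{window} give the claim.
\item[(B)] $d=3$ and $\Theta\ge\beta$. Since $h_n(1)=(n+1)h_n(0)-\beta$, formula \eqref{w} gives $w\ge h_n(0)$, and Lemma \ref{linear} applies.
\end{enumerate}
By \eqref{hilb},
\begin{equation}\label{theta}
\Theta=\sum_{i<n}b_i\gamma_i-\varepsilon\,\frac{n^2-1}n,
\end{equation}
where
\[\gamma_i=\binom{n-i+d-2}{d-1}\Big(1-\frac{n-i+d-1}{nd}\Big)>0.\]

If $d\ge4$, then $\gamma_0\ge(n-1)(n+1)(n+2)/8$. Since $(n+1)(n+2)\ge6n$, we get
\[\Theta\ge2\gamma_0-n(n-1)\ge c.\]

Now let $d=3$. Then
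\[\gamma_0=\tfrac{n^2-1}3,\quad\gamma_1=\tfrac{(n-1)(2n-1)}6,\quad\gamma_2=\tfrac{(n-1)(n-2)}3,\quad\gamma_3=\tfrac{(n-2)(n-3)(2n+1)}{6n}.\]
The last two expressions vanish when the index is at least $n$, so they may be used for all $n\ge2$. Also $\gamma_0\ge\gamma_1\ge\gamma_2$.

Suppose $b_1=0$. Then $\beta=0$ and $P/n=\delta(n+1)(n+2)/6\in\frac13\mathbf Z$, so $\varepsilon\le2n/3$. Hence $\Theta=(n^2-1)(\delta/3-\varepsilon/n)\ge0$, and (B) holds.

Suppose $b_1\ge1$, and put
\[\Theta_0=2\gamma_0+\gamma_1-(n-1)\frac{n^2-1}n=(n-1)\Big(\frac12+\frac1n\Big)\ge1.\]
There are four cases. In each we use that $\Theta$ is an integer.
\begin{enumerate}
\item If $b_0+b_1+b_2\ge5$, then
\[\Theta\ge\Theta_0+2\gamma_2=c+\frac{(n-1)(n-2)(n-3)}{6n}\ge c.\]
\item If $b_2=0$ and $b_0+b_1\le4$, then $\beta=b_1\le2$ and $\Theta\ge\Theta_0+(b_1-1)\gamma_1$. So (B) holds.
\item If $(b_0,b_1,b_2)=(2,1,1)$ and all later $b_i$ vanish, then $\beta=3$ and $\Theta\ge\Theta_0+\gamma_2$. For $n=2$ this gives (A). For $n\ge3$ it gives $\Theta\ge7/3$, hence (B).
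\item If $(b_0,b_1,b_2)=(2,1,1)$ and $b_3\ge1$, then
\[\Theta\ge\Theta_0+\gamma_2+\gamma_3=c+\frac{(n-2)(n-7)}6.\]
This gives (A) unless $n=4$ or $5$, where it reads $\Theta\ge c-1$. In these two dimensions any further positive term in \eqref{theta} gives (A). So we may assume $b_3=1$, and also $b_4=0$ if $n=5$. For $n=5$ we then have $\beta=6\le9\le\Theta$, and (B) holds.
\end{enumerate}

We are left with $n=4$ and $(b_0,\dots,b_3)=(2,1,1,1)$. Here $b_4\le1$. Otherwise a section of $L(-1)$ would vanish on $D$, so that $H^0(L(-2))\ne0$. Restricting to $X_1$ and multiplying by linear forms would give $b_1\ge2$.

Finally let $b_4=0$. Then $h_4(3)=104$, $v=13$ and $\varepsilon=3$, so $(w,s)$ is $(5,-1)$ or $(4,4)$. Since $h_4(0)=5$, Lemma \ref{linear} gives $t_1(5)=0$. Since $h_4(1)=19$ and the increments are nonincreasing, $t_1(4)\le19/5<4$.
\end{proof}

The excluded case is that of quartics on a four-dimensional quadric. It needs a different degeneration.

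\begin{lemma}\label{quadric}
If $n=4$ and $(b_0,\dots,b_4)=(2,1,1,1,1)$, then $h_4(3)=105$ and $t_3(21)=0$.
\end{lemma}

\begin{proof}
The first claim is \eqref{hilb}. Let $\{p_1,p_2\}$ be the fibre over a general point of $\PP^4$. Take affine coordinates $u$ centred at this point, with hyperplane at infinity $H=\{x_0=0\}$. Choose $0\ne\sigma\in H^0(L(-1))$, and choose $\sigma'\in H^0(L)$ such that $\sigma'/(\sigma x_0)$ takes the values $0,1$ at $p_1,p_2$.

Consider the sections $\sigma f+\sigma'g$, with $f$ a quartic and $g$ a cubic form. Expand them at $p_1$ and $p_2$ in the frame $\sigma x_0^4$. Rescale $u$ by a parameter tending to $0$, and rescale the coefficients of $f,g$ inversely. The pair of expansions tends to $(f,f+g)$, where $f,g$ are now polynomials of degrees $\le4$ and $\le3$.

These limits form a space of dimension $70+35=105$, which is therefore the limit of $H^0(L(3))$. It is the space of pairs $(F_1,F_2)$ of quartics on $\PP^4$ with $F_1|_H=F_2|_H$. By semicontinuity, it suffices to show that such a pair is zero if $F_1$ is singular at $13$ general points and $F_2$ at $8$ general points.

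We use Theorem \ref{main1} on $\PP^4$, proved in Section 3. The possible $F_1$ form a space of dimension $5$. It restricts isomorphically onto a space $U$ of quartics on $H$, because $13$ general double points kill the cubics. A general double point of $H$ imposes $4$ conditions on $U$, because $13$ double points and a general subscheme of length $4$ of a double point are independent on quartics. Hence $U$ is killed by a double point $2p\cap H$ and a simple point $q$, for general $p,q\in H$.

Apply Lemma \ref{horace} to $V=\{F_2:F_2|_H\in U\}$, with $W$ the union of $2p$ and six general double points, and with one point $q$. We are reduced to the cubics which are singular at six general points and vanish on $2^*q$ and at $p$. Up to a scalar, exactly one cubic satisfies the conditions other than the one at $p$, and these conditions number $30+4=34$. This cubic does not contain $H$, since no quadric is singular at six general points. So it does not vanish at the general point $p$. Thus $F_2=0$, and then $F_1=0$.
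\end{proof}

\section{Induction}

\begin{proof}[Proof of Theorem \ref{main1}]
By Section 3 we may assume that $\delta\ge2$ and that $Z$ consists of double points. We use induction on $n$, the case $n=1$ being Lemma \ref{window}. Let $n\ge2$. With the notation of Section 5, it suffices to prove
\[t_d(k)\le\max\{s,0\}\]
for the two values of $k$. By Lemma \ref{quadric}, we may assume that the conclusion of Lemma \ref{condb} holds.

The divisor $D$ also has degree $\delta\ge2$. By induction, $v$ general double points and $\varepsilon$ general simple points of $D$ kill $H^0(D,L(d))$. Apply Lemma \ref{horace} with $W$ the union of $w$ general double points of $X$ and $v$ double points supported on $D$. It bounds $t_d(k)$ by the dimension of the subspace of $R$ vanishing at $v$ general points of $D$. Here $R$ is the space of sections of $L(d-1)$ which are singular at the $w$ points and vanish on $2^*q_1,\dots,2^*q_\varepsilon$.

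Any $\varepsilon<n$ points of $\PP^n$ lie on a hyperplane. Since $D$ is general, the $q_i$ are therefore general points of $X$. Each $2^*q_i$ has colength one in $2q_i$. Lemma \ref{window} and \eqref{w} give
\[\dim R\le t_{d-1}(w+\varepsilon)+\varepsilon\le\max\{v+s,\ c+\varepsilon\}.\]
The sections in $R$ which vanish on $D$ form a space of dimension $t_{d-2}(w)$. General points of $D$ impose independent conditions on $R$ until only these sections remain. Hence
\[t_d(k)\le\max\{s,\ c+\varepsilon-v,\ t_{d-2}(w)\}.\]
Lemmas \ref{conda} and \ref{condb} complete the proof.
\end{proof}

\section{Higher multiplicities}

Fix $m\ge2$; for $m=1$ Theorem \ref{main2} is trivial. Let
\[\lambda_\mu=\binom{n+\mu-1}n,\qquad\lambda'_\mu=\binom{n+\mu-2}{n-1}\]
be the lengths of a point of multiplicity $\mu$ in $X$ and in $D$, and put $\lambda=\lambda_m$. Note that $\lambda_\mu\le\mu\lambda'_\mu$.

The $i$-th \emph{slice} of a scheme $Y$ is $(Y:iD)\cap D$. For $U\subseteq H^0(L(e))$ put
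\[U_i=\{G|_D:y^iG\in U\}\subseteq H^0(D,L(e-i)).\]
Filtering by powers of $y$, we see that
\begin{equation}\label{graded}
\operatorname{rank}(U\to\OO_Y)\ \ge\ \sum_i\operatorname{rank}\big(U_i\to\OO_{(Y:iD)\cap D}\big).
\end{equation}

\begin{lemma}\label{jets}
Let $e\ge nm^2$ and $U\subseteq H^0(L(e))$. Let $\rho_\mu$ be the number of conditions imposed on $U$ by a general point of multiplicity $\mu\le m$.
\begin{enumerate}
\item If $\rho_m<\lambda_m$, then $\dim U\le m\,h_{n-1}(e)$, and $\dim U\le m^2h_{n-1}(e)\rho_\mu/\lambda_\mu$ for every $\mu\le m$.
\item In all cases $\dim U\le h_n(e)\rho_\mu/\lambda_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second statement is trivial if $\rho_\mu=\lambda_\mu$. Otherwise it follows from the first, since $m^2h_{n-1}(e)\le h_n(e)$ by \eqref{hilb}. We prove the first by induction on $n$. For $n=1$ the Wronskian criterion gives $\rho_\mu=\min\{\mu,\dim U\}$, and the claim is clear.

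Let $n\ge2$, and take $D$ general with respect to $U$. We differentiate with respect to $D$, as in the theory of generic initial ideals \cite{Gr}. A section $y^iG\in U$ extends to a family
\[\Big(y-\sum a_jx_j\Big)^iG_a\in U,\]
where $y,x_1,\dots,x_n$ are coordinates on $\PP^n$. Differentiating in $a_j$ gives $x_jU_i\subseteq U_{i-1}$. In particular $\dim U_i$ is nonincreasing in $i$.

Suppose $0\ne G\in U_{m-1}$. Then $U_i$ contains the products of $G$ with all forms of degree $m-1-i$. By \eqref{graded} this gives $\rho_m=\lambda_m$, a contradiction. Hence $\dim U\le m\dim U_0\le m\,h_{n-1}(e)$. Finally, the second statement on $D$ gives
\[\dim U_0\le h_{n-1}(e)\frac{\rho_\mu}{\lambda'_\mu}\le m\,h_{n-1}(e)\frac{\rho_\mu}{\lambda_\mu}.\qedhere\]
\end{proof}

From now on $n\ge2$ and $d\ge20nm^9$. Put
\[P=h_{n-1}(d),\qquad\eta=\frac P{4m},\qquad\kappa=(3m\lambda)^2.\]
Since $\lambda\le m^n$ and $P\ge(d/n)^{n-1}\ge20m^{3n+3}$, we have $P\ge20m^3\lambda^3$. Hence
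\begin{equation}\label{num1}
\lambda^2\le\kappa\le\eta,\qquad\kappa\lambda\le2\eta\le P.
\end{equation}
By \eqref{hilb}, $h_n(d)\ge20m^9P$ and $h_{n-2}(d)\le P/(20m^9)$. Therefore
\begin{equation}\label{num2}
m\,h_{n-2}(d)\le\eta/2,\qquad h_{n-1}(d-j)\ge P-\eta/2\quad(0\le j\le2m).
\end{equation}

A \emph{free point} is a fat point of multiplicity at most $m$ at a general point of $X$. A \emph{special point} is a scheme $\mu q$ or $\mu^*q$, with $\mu\le m$ and $q$ general on $D$. The residual of a special point is special or empty. Its slices are fat points of $D$, and the length of each slice is at most $1-1/m$ times that of the preceding one.

\begin{prop}\label{approx}
Let $d-m\le e\le d$. Let $Y$ be a general union of special points and of free points, the latter of total degree at least $m^2P$. Assume that $\deg(Y\cap D)\le P-3\eta$. Then
\[h^0(I_Y\otimes L(e))\le\max\{h_n(e)-\deg Y,\ \kappa\}.\]
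\end{prop}

\begin{proof}
Free and special points form at most $3m$ irreducible families, of lengths $l_a\le\lambda$. Let $\mathbf k$ be the type of $Y$ and let $\mathbf 1=(1,\dots,1)$. The sum of the increments at $\mathbf k+j\mathbf 1$ is nonincreasing in $j$ and lies in $[0,3m\lambda]$. So it takes the same value at $j$ and $j+1$ for some $j\le3m\lambda$, and Lemma \ref{stat} applies at $\mathbf k+j\mathbf 1$. It gives a subspace $U$ with
\begin{equation}\label{hall}
t(\mathbf k)\le\dim U-\sum k_a\rho_a+\kappa.
\end{equation}
If $\rho_a=l_a$ for all $a$, then all earlier increments are maximal, and $t(\mathbf k)=h_n(e)-\deg Y$.

Suppose that $\rho_a<l_a$ for some family of free points. By Lemma \ref{jets}, a free point of length $l$ imposes at least $l\dim U/(m^2P)$ conditions on $U$. Thus $\sum k_a\rho_a\ge\dim U$, and \eqref{hall} gives $t(\mathbf k)\le\kappa$.

Suppose finally that $\rho_a<l_a$ occurs only for special points. Let $I$ be the set of $i<m$ such that a general $m$-fold point of $D$ fails to impose independent conditions on $U_i$. By \eqref{graded}, $I$ is not empty and
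\[\sum k_a(l_a-\rho_a)\le|I|(P-3\eta).\]
For $i\in I$, Lemma \ref{jets} on $D$ and \eqref{num2} give $\dim U_i\le\eta/2$. Hence
\[h_n(e)-\dim U\ge\sum_{i\in I}\big(h_{n-1}(e-i)-\dim U_i\big)\ge|I|(P-\eta).\]
Now \eqref{hall} gives $t(\mathbf k)\le h_n(e)-\deg Y-2\eta+\kappa\le h_n(e)-\deg Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We use induction on $n$. For curves the statement is the Wronskian criterion, so let $n\ge2$. After adding general simple points, it suffices to show that a union $Z$ of free points with $\deg Z\ge h_n(d)$ kills $H^0(L(d))$. Choose a multiplicity $\mu$ whose points have total degree at least $h_n(d)/m$.

\emph{Step 1: producing simple points on $D$.} Suppose $\mu\ge2$. Starting from $Z_0=Z$, we construct unions $Z_j$ of free and special points, for $0\le j\le\mu-1$, such that
\begin{equation}\label{inv}
\deg Z_j\ge h_n(d-j),\qquad\deg(Z_j\cap D)\le P-3\eta.
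\end{equation}
Given $Z_j$, use \eqref{num2} to write
\[h_{n-1}(d-j)-\deg(Z_j\cap D)=v_j\lambda'_\mu+\varepsilon_j,\qquad v_j\ge0,\quad0\le\varepsilon_j<\lambda'_\mu.\]
Move $v_j$ free points of multiplicity $\mu$ onto $D$, and apply Lemma \ref{horace} to $\varepsilon_j$ more of them. The trace is a general union of fat points of $D$ of degree $h_{n-1}(d-j)$. It kills $H^0(D,L(d-j))$ by induction, since $d-j\ge20(n-1)m^9$.

Let $Z_{j+1}$ be the residual scheme given by the lemma. If it kills $H^0(L(d-j-1))$, then $Z_j$ kills $H^0(L(d-j))$. The degree has dropped by $h_{n-1}(d-j)$, and
\[\deg(Z_{j+1}\cap D)\le(1-1/m)P+\lambda^2\le P-3\eta.\]
So \eqref{inv} is preserved. Each step uses free points of total degree at most $mP+\lambda^2\le2mP$, so enough points are available. At the end the free points still have total degree at least $h_n(d)-2m^2P\ge2m^2P$.

In $Z_{\mu-1}$, the $v_0=\lfloor P/\lambda'_\mu\rfloor\ge\kappa$ points moved first have become simple points of $D$. Call this set $S$, and write $Z_{\mu-1}=Y\cup S$ and $e=d-\mu+1$. If $\mu=1$, we reach the same situation, with \eqref{inv}, by moving $\kappa$ simple points onto $D$.

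\emph{Step 2: conclusion.} By \eqref{inv} and Proposition \ref{approx},
\[h^0(I_Y\otimes L(e))\le\max\{|S|,\kappa\}=|S|.\]
Since $S$ is general on $D$, it suffices to show that no nonzero section in this space vanishes on $D$. In other words, $Y:D$ must kill $H^0(L(e-1))$.

By \eqref{inv} and \eqref{num2},
\[\deg(Y:D)\ge h_n(e)-(P-3\eta)\ge h_n(e-1)+2\eta.\]
Remove $\kappa$ free points from $Y:D$. By \eqref{num1}, what remains has degree at least $h_n(e-1)$ and satisfies the hypotheses of Proposition \ref{approx}. So it leaves a space of sections of dimension at most $\kappa$. The $\kappa$ removed points are general on $X$, and they kill this space.
\end{proof}

\end{document}
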